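\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{re}[theorem]{Remark}
\newtheorem{problem}{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\rmd}{\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\dist}{dist}

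\begin{document}
\title[Action--angle coordinates for the ILW equation]
{Global action--angle coordinates and almost periodicity for the intermediate long wave equation in the sharp well-posedness space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the long-time dynamics of the intermediate long wave equation on the circle, for every depth and for data of any size. For $-\frac12<s\le0$ we construct a homeomorphism from the real mean-zero elements of $H^s(\T)$ onto the sequence space $h^{s+1/2}$ under which the equation rotates each coordinate at a constant speed. Every solution in the sharp well-posedness range is therefore almost periodic in time. We also solve the periodic inverse spectral problem for the Lax operator, prove a nonlinear Parseval identity, and show that the isospectral sets are Lyapunov stable tori.

The central ingredient is that one half of the Bloch curve of the nonlocal Lax operator is a half-plane slit along the spectrum. The actions are integrals of a harmonic measure of this domain, and the angles are the monodromies of a canonically normalized Bloch function. The proof uses neither an explicit formula for the flow nor high-energy asymptotics of eigenfunctions.
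\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The subject of this work is the periodic Cauchy problem for the intermediate long wave (ILW) equation
\begin{equation}\label{eq:ILW}
\left\{\begin{array}{l}
\partial_tu-\partial_x\mathcal M_\delta u+\partial_x(u^2)=0,\\
u(0,x)=u_0(x),
\end{array}\right.
\qquad (t,x)\in\R\times\T,\quad \T=\R/2\pi\Z,
\end{equation}
where $u$ is real-valued, the depth $\delta>0$ is fixed, and
\[
\mathcal M_\delta:=D\coth(\delta D)-\delta^{-1},\qquad D:=-i\partial_x .
\]
The equation models internal waves in a stratified fluid of finite depth \cite{Joseph,KKD}. It becomes the Benjamin--Ono (BO) equation as $\delta\to\infty$ and, after rescaling, the Korteweg--de Vries (KdV) equation as $\delta\to0$ \cite{ABFS}. Its Lax pair goes back to Kodama, Ablowitz, and Satsuma \cite{KAS}.

The long-time behaviour of BO is now well understood. On the line, Gassot, G\'erard, and Miller \cite{GGM} deduced soliton resolution from G\'erard's explicit formula \cite{Gerard}. Rough data were then treated by Badreddine, Killip, and Vi\c{s}an \cite{BKV} and by Pan and Tian \cite{PT}. The latter work combines long-time asymptotics in $H^s$, $s>-\frac12$, with direct and inverse spectral theory, and it singles out soliton resolution for ILW as an important open problem.

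On the circle no wave escapes, and the counterpart of soliton resolution reads as follows: \emph{every solution is a nonlinear superposition of countably many periodic waves, each with a constant amplitude and a constant frequency}. This is the mechanism behind the recurrence observed by Zabusky and Kruskal \cite{ZK}. For KdV it was established by McKean and Trubowitz \cite{MT}, Kappeler and P\"oschel \cite{KP}, and Kappeler and Topalov \cite{KT}. To state the result for BO, let $H^s_0$ be the space of real elements of $H^s(\T)$ with mean zero, and let $h^r$ be the space of complex sequences with $\sum_{n\ge1}n^{2r}|z_n|^2<\infty$.

\begin{prop}[G\'erard and Kappeler \cite{GK}; G\'erard, Kappeler, and Topalov \cite{GKT}]\label{prop:GKT}
For $s>-\frac12$ there is a homeomorphism $H^s_0\to h^{s+1/2}$ under which the BO flow rotates each coordinate at a constant speed. In particular, all BO solutions in $H^s(\T)$ are almost periodic in time.
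\end{prop}

For ILW, the sharp Cauchy theory is available.

\begin{prop}[Gassot and Laurens \cite{GL}]\label{prop:GL}
For $s>-\frac12$, the solution map of \eqref{eq:ILW} on smooth data extends to a continuous map $H^s(\T;\R)\to C(\R;H^s(\T;\R))$.
\end{prop}

We denote this flow by $S_t$. The equation is ill-posed for $s<-\frac12$ \cite{CFLOP}. Harrop-Griffiths, Killip, and Vi\c{s}an \cite{HKV} identified the self-adjoint form of the Lax operator that we use, and proved that orbits are bounded and equicontinuous in $H^s$ for $-\frac12<s\le0$. Special periodic and multiphase solutions were constructed in \cite{AFSS,Kri}. Direct scattering on the line was developed recently by Perry and Wu \cite{PW} and by Killip, Vi\c{s}an, and Wu \cite{KVW}. To our knowledge, the following problems have remained open even for small smooth data.

\begin{problem}
Which spectral data of the ILW Lax operator determine a periodic potential?
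\end{problem}
\begin{problem}
Which data occur? Does ILW have global action--angle coordinates, as its two limiting equations do?
\end{problem}
\begin{problem}
What is the long-time behaviour of a general solution of \eqref{eq:ILW}? Is it almost periodic?
\end{problem}

The difficulties can be summarized as follows.
\begin{enumerate}[(I)]
\item The Lax operator is a differential-difference operator with an imaginary shift. It has no $2\times2$ transfer matrix, so the discriminant and the Dirichlet eigenvalues of the KdV theory are not available.
\item The BO theory rests on a rank-one commutator between the Lax operator and the shift of the Hardy space. No such relation, and no explicit formula, is known at finite depth.
\item For $s<0$ the potential is a distribution, and its Fourier coefficients may be unbounded. Perturbation theory for individual high-energy eigenfunctions is then delicate.
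\end{enumerate}

We solve Problems 1--3. Three observations make this possible.
\begin{itemize}
\item The Floquet operators are self-adjoint, up to a scalar, on \emph{two} parallel lines of quasimomenta. Between these lines each admissible energy carries exactly one Bloch solution.
\item Two potentials with the same spectral data are intertwined by a holomorphic family of unitary operators, and such a family is constant.
\item The actions are the data of a monotone free boundary problem. They therefore obey a comparison principle.
\end{itemize}

\subsection{Main results}
Put $a:=2\delta$ and $b:=\pi/a$. Up to an additive constant, the Lax operator is
\[
L_u=D+a^{-1}e^{-aD}-u\qquad\text{on }L^2(\R).
\]
Its spectrum $\sigma(u)$ consists of bands $\sigma_0,\sigma_1,\dots$, separated by possibly empty gaps $\gamma_n=(\max\sigma_{n-1},\min\sigma_n)$. We show in Section~\ref{sec:floquet} that for each $E$ in
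\[
\Omega_u:=\{\Im E>-b\}\setminus\sigma(u)
\]
the equation $L_u\psi=E\psi$ has, up to a factor, exactly one solution $\psi=e^{i\theta x}p(x)$ with $p$ periodic and $-b<\Im\theta<0$. The \emph{actions} are
\begin{equation}\label{eq:actions}
I_n(u):=\frac1b\int_{\gamma_n}|\Im\theta(\la)|\,\rmd\la,\qquad n\ge1 .
\end{equation}
In Section~\ref{sec:angles} we normalize $\psi$ canonically as a multivalued holomorphic function of $E$. If $\gamma_n\ne\emptyset$, it is multiplied by a unimodular constant $e^{-i\alpha_n(u)}$ when $E$ goes once counterclockwise around $\sigma_0\cup\dots\cup\sigma_{n-1}$. This defines the \emph{angles} $\alpha_n(u)\in\T$.

\begin{theorem}[The inverse spectral problem]\label{thm:inverse}
Let $s>-\frac12$ and $u,v\in H^s_0$.
\begin{enumerate}[(i)]
\item $\sigma(u)=\sigma(v)$ if and only if $I_n(u)=I_n(v)$ for all $n\ge1$.
\item If $\sigma(u)=\sigma(v)$ and $\alpha_n(u)=\alpha_n(v)$ for every open gap, then $u=v$.
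\end{enumerate}
\end{theorem}

\begin{re}
Theorem~\ref{thm:inverse} answers Problem 1. Formula \eqref{eq:actions} is the analogue of the Flaschka--McLaughlin actions for KdV \cite{FM}. The use of the quasimomentum on a slit domain follows Marchenko and Ostrovskii \cite{MO}. The idea of labelling an isospectral set by characters of a fundamental group is taken from Sodin and Yuditskii \cite{SY}.
\end{re}

To describe the range of the spectral data, set
\[
\zeta_n(u):=\sqrt{I_n(u)}\,e^{i\alpha_n(u)},\qquad \Phi(u):=(\zeta_n(u))_{n\ge1},
\]
with $\zeta_n(u)=0$ when $\gamma_n$ is empty.

\begin{theorem}[Global action--angle coordinates]\label{thm:coordinates}
For every $-\frac12<s\le0$, the map $\Phi:H^s_0\to h^{s+1/2}$ is a homeomorphism. Moreover:
\begin{enumerate}[(i)]
\item Each $I_n$ is real analytic on $H^s_0$. The flow of $\partial_tu=\partial_x\nabla I_n(u)$ is global, multiplies $\zeta_n$ by $e^{it}$, and fixes the other coordinates.
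\item For $u\in H_0^0$,
\begin{equation}\label{eq:parseval}
\frac1{2\pi}\int_\T u^2\,\rmd x=2\sum_{n\ge1}n|\zeta_n(u)|^2 .
\end{equation}
\item $\Phi$ maps $\Iso(u):=\{v\in H^s_0:\sigma(v)=\sigma(u)\}$ onto the compact torus $\{z:|z_n|=|\zeta_n(u)|\text{ for all }n\}$.
\end{enumerate}
\end{theorem}

\begin{re}
Theorem~\ref{thm:coordinates} answers Problem 2. The term ``action--angle coordinates'' is meant in the sense of (i). We prove that the angles are continuous, and we do not study their differentiability or their mutual Poisson brackets.
\end{re}

\begin{theorem}[Long-time dynamics in the sharp well-posedness space]\label{thm:dynamics}
Let $-\frac12<s\le0$ and $u_0\in H^s_0$. There are real numbers $\omega_n$, depending only on $\delta$ and the actions of $u_0$, such that
\begin{equation}\label{eq:linear}
\zeta_n(S_tu_0)=e^{i\omega_nt}\zeta_n(u_0),\qquad n\ge1,\quad t\in\R .
\end{equation}
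The following conclusions hold.
\begin{enumerate}[(i)]
\item The map $t\mapsto S_tu_0$ is Bohr almost periodic with values in $H^s$. If $u_0\in H^{1/2}$, it is Bohr almost periodic with values in $H^{1/2}$.
\item If $v_0\to u_0$ in $H^s_0$, then $\sup_{t\in\R}\dist_{H^s}(S_tv_0,\Iso(u_0))\to0$.
\item Potentials with finitely many open gaps are smooth, are dense in $H^s_0$, and generate quasi-periodic solutions. Those with one open gap generate travelling waves that are orbitally stable in $H^s_0$.
\end{enumerate}
\end{theorem}

\begin{re}
Theorem~\ref{thm:dynamics} answers Problem 3, and extends Proposition~\ref{prop:GKT} to every finite depth in the stated range of $s$. A nonzero mean $c$ is restored by $u\mapsto c+u(t,x-2ct)$, which only replaces $\omega_n$ by $\omega_n-2cn$. Soliton resolution on the line is not addressed here.
\end{re}

\subsection{Plan of the proof}
Section~\ref{sec:prelim} collects facts on the Floquet operators and on subharmonic functions. Section~\ref{sec:floquet} constructs the quasimomentum on $\Omega_u$ and bounds the residue of the resolvent by a Blaschke product. Section~\ref{sec:actions} proves the comparison principle and relates the actions to the $H^s$ norm. Section~\ref{sec:angles} defines the angles and proves Theorem~\ref{thm:inverse}. Section~\ref{sec:flows} finds Lax pairs with bounded generators for the flows of the quasimomentum, and computes their effect on the angles. Section~\ref{sec:coordinates} obtains surjectivity and \eqref{eq:parseval} from a constrained minimization, and proves Theorem~\ref{thm:coordinates}. Section~\ref{sec:dynamics} proves Theorem~\ref{thm:dynamics}.

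\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}
In Sections~\ref{sec:prelim}--\ref{sec:flows} we fix $-\frac12<s<0$ and $r\in(\frac14-\frac s2,\frac12)$. Potentials are real elements of $H^s(\T)$, and constants may depend on $\delta$ and $s$. We omit the subscript $u$ when no confusion can arise. On $k$, $\varphi$, and $V$, the subscript $0$ refers to the zero potential.

\begin{center}
\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{@{}p{0.2\textwidth}p{0.74\textwidth}@{}}
\toprule
Symbol & Meaning\\
\midrule
$(q,p)$, $\langle q,p\rangle$ & $(q,p)=\frac1{2\pi}\int_\T qp$ and $\langle q,p\rangle=(\bar q,p)$. Gradients refer to $(\cdot,\cdot)$.\\
$\|\cdot\|$ & The norm of $L^2(\T)$, or the corresponding operator norm.\\
$f$, $B$, $\mu$ & $f(\xi)=\xi+a^{-1}e^{-a\xi}$, $B=e^{-aD}$, and $\mu=a^{-1}e^{-a\theta}$.\\
$\cS$, $\HH$ & The strip $\{-b<\Im\theta<0\}$ and the half-plane $\{\Im E>-b\}$.\\
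$G_\HH$ & Green function: $G_\HH(E,\la)=\log\frac{|E-\la+2ib|}{|E-\la|}$ for $\la\in\R$.\\
$\cQ$ & Form space, with $\|p\|_\cQ^2=\sum_nf(n)|\widehat p(n)|^2$.\\
\bottomrule
\end{tabular}
\end{center}

\subsection{Preliminaries}
Since $f(\xi)\gtrsim\langle\xi\rangle$ on $\R$, we have $\cQ\subset H^{1/2}$. We use the standard product estimates
\begin{equation}\label{eq:product}
\begin{gathered}
|\langle p,uq\rangle|\lesssim\|u\|_{H^s}\|p\|_{H^r}\|q\|_{H^r},\qquad H^s\cdot H^{1/2}\subset H^{s-\varepsilon},\\
H^m\cdot H^{m'}\subset H^m\quad\text{if }m'>\tfrac12\text{ and }m'\ge|m|.
\end{gathered}
\end{equation}
For $\theta\in\C$, the Floquet operator is
\[
L(\theta):=f(D+\theta)-u=D+\theta+\mu B-u:\cQ\to\cQ^* ,
\]
and $L_u$ is the direct integral of these operators over $\theta\in[0,1)$. They satisfy
\begin{equation}\label{eq:cov}
L(\theta+1)=e^{-ix}L(\theta)e^{ix}.
\end{equation}
We call a family of operators \emph{covariant} if it obeys \eqref{eq:cov}. Note that $\mu>0$ on $\R$, $\mu<0$ on $\R-ib$, and $\Im\mu>0$ in $\cS$.

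\begin{lemma}[The Floquet family]\label{lem:family}
\leavevmode
\begin{enumerate}[(i)]
\item $L(\theta)-E$ is Fredholm of index zero and analytic in $(\theta,E,u)$. For $\theta\in\partial\cS$, the operator $L(\theta)-\theta$ is self-adjoint in $L^2(\T)$ with compact resolvent. Near any such $\theta$, each eigenvalue splits into holomorphic branches, with holomorphic eigenvectors that are orthonormal on $\partial\cS$.
\item If $L(\theta)p=Ep$, then $p\in H^{1+s}$. For bounded $\theta$ and $\|u\|_{H^s}$, one has $\|p\|_\cQ\lesssim\langle E\rangle^{1/2}\|p\|$.
\item For real $\theta$, the eigenvalues $\la_0(\theta)\le\la_1(\theta)\le\cdots$ are continuous in $(\theta,u)$, and $\la_n(\theta)=n+O(\langle n\rangle^{2r})$ uniformly on bounded subsets of $H^s$.
\end{enumerate}
\end{lemma}

\begin{proof}
For bounded $\theta$ and large $|n|$ we have $|f(n+\theta)|\asymp f(n)$. By \eqref{eq:product}, $u+E$ is compact from $\cQ$ to $\cQ^*$. This gives the Fredholm property. If $\mu$ is real, the form of $L(\theta)-\theta$ is symmetric, so $L(\theta)-\theta\pm i$ is injective and hence invertible. The restriction to $\{p\in\cQ:L(\theta)p\in L^2\}$ is thus self-adjoint with compact resolvent. The resolvent is holomorphic in $\theta$, and Rellich's theorem \cite[Chapter VII]{Kato} completes (i).

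For (ii), pair the equation $f(D+\theta)p=(u+E)p$ with the function obtained by multiplying $\widehat p(n)$ by the phase of $f(n+\theta)$. This gives $\|p\|_\cQ^2\lesssim\langle E\rangle\|p\|^2+\|p\|_{H^r}^2$, and the last term is absorbed by interpolation. The same equation and \eqref{eq:product} give first $p\in H^{1+s-\varepsilon}$ and then $p\in H^{1+s}$.

For $\theta\in[0,1]$, \eqref{eq:product} gives $\pm u\le Cf(D+\theta)^{2r}$ as forms. The $n$th eigenvalue of $f(D+\theta)$ is $n+O(\log(2+n))$, so the min--max principle proves (iii).
\end{proof}

The $n$th band is $\sigma_n:=\la_n(\R)$, and $\sigma(u)=\bigcup_n\sigma_n$. The integrated density of states satisfies
\begin{equation}\label{eq:ids}
k_u(\la):=\int_0^1\#\{n:\la_n(\theta)\le\la\}\,\rmd\theta=\la+O(\la^{2r}),\qquad\la\to+\infty .
\end{equation}

We call a function $F$ on a planar domain \emph{negligible} if the area integral of $|F|$ over the part of the domain where $|E|<R$ is $o(R^3)$. For the potential theory used below, see \cite{AG}.

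\begin{lemma}[A Phragm\'en--Lindel\"of principle]\label{lem:PL}
\leavevmode
\begin{enumerate}[(i)]
\item Green potentials in a half-plane $\{\Im E>c\}$ are negligible. So is every nonnegative superharmonic function $F$ with $F(E_j)=o(\Im E_j)$ along some sequence with $\Im E_j\to\infty$.
\item If $F\ge0$ is continuous on $\overline\HH$, subharmonic in $\HH$, negligible, and zero on $\partial\HH$, then $F=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $c=0$. A nonnegative superharmonic function is the sum of $\tau\Im E$ with $\tau\ge0$, a Green potential, and a Poisson integral. The hypothesis in (i) forces $\tau=0$. The Green kernel with pole $z$ has integral $O(R^3\Im z/(R^2+|z|^2))$ over $|E|<R$. The Poisson kernel with pole $\la$ has integral $O(R^3/(R^2+\la^2))$. Dominated convergence proves (i).

In (ii), extend $F$ by zero. The extension is subharmonic in $\C$, so the mean value inequality gives $F=o(|E|)$. The classical Phragm\'en--Lindel\"of theorem in $\HH$ gives $F=0$.
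\end{proof}

\section{The quasimomentum on the slit half-plane}\label{sec:floquet}

\subsection{Counting Bloch solutions}

\begin{prop}[One Bloch solution for each energy]\label{prop:count}
For $E\in\Omega_u$ there is exactly one $\theta=\theta(E)\in\cS/\Z$ at which $L(\theta)-E$ is not invertible. The inverse has a simple pole there, with residue
\[
K(E)=p\,(q,\cdot),\qquad L(\theta)p=Ep,\quad L(\theta)^tq=Eq,\quad (q,L'(\theta)p)=1,
\]
where $L(\theta)^t=-D+\theta+\mu B^{-1}-u$. Locally, $\theta$ and suitable choices of $p,q\in H^{1+s}$ are analytic in $(E,u)$, and
\begin{equation}\label{eq:grad}
\theta'(E)=(q,p)=\tr K(E),\qquad \nabla_u\theta(E)=pq .
\end{equation}
\end{prop}

\begin{proof}
The spectrum of $L(\theta)$ lies in $\sigma(u)$ for $\theta\in\R$, and in $\R-ib$ for $\theta\in\R-ib$. Hence $L(\theta)-E$ is invertible on $\partial\cS$, and
\begin{equation}\label{eq:resbd}
\|(L(\theta)-E)^{-1}\|\le\dist(E,\partial\Omega_u)^{-1},\qquad\theta\in\partial\cS .
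\end{equation}
By the analytic Fredholm theorem and \eqref{eq:cov}, the values of $\theta$ at which invertibility fails form a finite subset of $\cS/\Z$. By the operator Rouch\'e theorem \cite{GS}, their total multiplicity is locally constant on the connected open set $\{(E,u):E\in\Omega_u\}$.

For $u=0$, this multiplicity is the number of solutions of $f(\xi)=E$ in $\cS$. Since $\Im f'<0$ on the convex set $\cS$, the function $f$ is univalent there. Also $f(-ib/2)=i(1-\pi/2)/a$ is a nonreal point of $\HH$. The total multiplicity is therefore always one. This gives the simple pole, the form of its residue, and the analytic dependence. Differentiating $L(\theta)p=Ep$ and pairing with $q$ gives \eqref{eq:grad}.
\end{proof}

Let $\widehat\Omega$ be obtained from $\Omega$ by adding the line $\partial\HH$ and both sides of each slit. If $\gamma_n\ne\emptyset$, let $\mathcal C_n$ be a simple counterclockwise loop in $\Omega$ surrounding exactly $\sigma_0,\dots,\sigma_{n-1}$. Put $\varphi_u:=-\Im\theta$.

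\begin{prop}[Boundary behaviour]\label{prop:boundary}
\leavevmode
\begin{enumerate}[(i)]
\item The bands have positive length, and $\max\sigma_{n-1}\le\min\sigma_n$. Equality holds only if $\la_{n-1}(\theta)=\la_n(\theta)$ for some real $\theta$. An interior point of a band is an eigenvalue for exactly two $\theta\in\R/\Z$. It is simple for both, and the two slopes have opposite signs.
\item The function $\theta$ extends to $\widehat\Omega$ and is a local coordinate at each boundary point. Boundary points correspond bijectively to pairs formed by a point of $\partial\cS/\Z$ and an eigenvalue branch at that point. The function $\Re\theta$ increases from left to right along $\partial\HH$, and counterclockwise around the slits. It increases by $n$ along $\mathcal C_n$. On the boundary, $K\,\rmd E=\Pi\,\rmd\theta$, where $\Pi$ is the orthogonal projection onto the eigenvector of the branch.
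\item The function $\varphi_u$ extends continuously to $\overline\HH$. It equals $0$ on $\sigma(u)$ and $b$ on $\partial\HH$, and
\begin{equation}\label{eq:thouless}
b-\varphi_u(E)=\frac1{2\pi}\int G_\HH(E,\la)\,\rmd k_u(\la),\qquad
\theta'(E)=\frac b\pi\int\frac{\rmd k_u(\la)}{(E+ib-\la)^2+b^2}.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\la\in\sigma(u)$. Consider all branches $E_j$ with $E_j(\theta_j)=\la$ for some $\theta_j\in\R/\Z$. None is constant. Otherwise the analytic Fredholm theorem would make $L(\theta)-\la$ noninvertible for every $\theta$, which is false on $\R-ib$. Let $m_j\ge1$ be the order of vanishing of $E_j-\la$.

For small $\varepsilon>0$, each of the equations $E_j(\theta)=\la\pm i\varepsilon$ has $m_j$ nonreal roots near $\theta_j$, and the two sets of roots are conjugate. Exactly $m_j$ of these $2m_j$ roots lie in $\cS$. Proposition~\ref{prop:count} therefore gives $\sum_jm_j\le2$. The number of eigenvalues below $\la$ is periodic in $\theta$, so upward and downward crossings are equally numerous. Only two cases remain: one branch with $m_j=2$, or two branches with $m_j=1$ and slopes of opposite signs.

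An interior point of $\sigma_n$ is attained by $\la_n$ at two different points of $\R/\Z$. This exhausts the count, so the point lies in no other band. If a common endpoint of two bands were attained at different values of $\theta$, it would be a critical value of two branches, which is excluded. This proves (i).

In the first case, $E_j$ maps a small half-disc in $\cS$ conformally onto a slit neighbourhood of $\la$. In the second, the increasing branch covers the lower side of $\la$ and the decreasing branch covers the upper side. By uniqueness, these maps invert $\theta(E)$.

On $\R-ib$ we have $L'(\theta)=1+a|\mu|B\ge1$, so every branch has slope at least one. The set of points of $\partial\HH$ that are attained is thus open. It is also closed and nonempty, so it is the whole line. A branch through a point of $\partial\HH$ produces a root in $\cS$ for each nearby $E\in\HH$, so there is only one such branch.

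On $\partial\cS$ the vector $q$ is a multiple of $\bar p$, which gives $K=\theta'\Pi$. Each band function contributes one period of $\theta$ to the boundary. This proves (ii).

Finally, $\varphi_u$ is nonnegative, harmonic off $\sigma(u)$, and zero on $\sigma(u)$, so it is subharmonic in $\HH$. The jump of its normal derivative across a band is the sum of the two values of $|\theta'|$, which is $k_u'$. Hence $\Delta\varphi_u=\rmd k_u$. The Riesz representation of the bounded function $b-\varphi_u$ is the first formula in \eqref{eq:thouless}, and differentiation gives the second.
\end{proof}

In particular, $\varphi_u$ is the bounded solution of a Dirichlet problem in $\Omega_u$. Thus $\sigma(u)$ determines $\varphi_u$ and all the actions. Also, $I_n>0$ exactly when $\gamma_n\ne\emptyset$, and
\begin{equation}\label{eq:kn}
k_u(\min\sigma_n)=n,\qquad k_u(\max\sigma_n)=n+1 .
\end{equation}

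\subsection{A bound for the residue}
Let $\beta$ be the Blaschke product of $\HH$ whose zeros are the two endpoints of each band. It converges by Lemma~\ref{lem:family}(iii).

\begin{lemma}\label{lem:K}
There is a constant $C_0$, depending only on $\delta$, such that
\begin{equation}\label{eq:K}
|\theta'|\le\|K\|\le C_0/|\beta|\qquad\text{in }\Omega .
\end{equation}
The function $w_u:=\log\bigl(C_0/|\beta\theta'|\bigr)\ge0$ is negligible.
\end{lemma}

\begin{proof}
The lower bound follows from \eqref{eq:grad}, since $K$ has rank one. Regard $e^{i\theta x}$ as a multiplication operator on $L^2(0,2\pi)$. Then $e^{i\theta x}(L(\theta)-E)^{-1}e^{-i\theta x}$ is $1$-periodic in $\theta$. The residue theorem on $\cS/\Z$ and \eqref{eq:resbd} give
\begin{equation}\label{eq:Kcrude}
\|K(E)\|\le C\dist(E,\partial\Omega)^{-1}.
\end{equation}
On the boundary, $\|K\|=|\theta'|$. Reflecting the bounded harmonic function $\varphi_u$ shows that $|\theta'|\le C$ on $\partial\HH$. It also shows that $|\theta'|\le C/\min(1,d)$ at points of a band at distance $d$ from its endpoints. Near an endpoint $e$ we have $\|K\|=O(|E-e|^{-1/2})$. So the boundary values of $|\beta|\|K\|$ are bounded by a constant depending only on $\delta$.

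Fix $\la\in\R$, and let $\pi_\la$ be the monic polynomial with the four zeros $\la\pm1$ and $\la\pm1-ib$. The function $|\pi_\la\beta|\|K\|$ is subharmonic in
\[
\Omega\cap\{|\Re E-\la|<1,\ \Im E<1\}.
\]
By \eqref{eq:Kcrude} it is bounded on the sides and the top of this region, so it is bounded inside. Since $|\pi_\la|\ge1$ when $\Re E=\la$, we obtain \eqref{eq:K} for $\Im E<1$. For $\Im E\ge1$ it follows from \eqref{eq:Kcrude}.

The function $-\log|\beta|$ is a Green potential in $\HH$, hence negligible. In the strip $-b<\Im E<0$, the denominator in \eqref{eq:thouless} has positive real part for every $\la$. Keeping only $|E|+1\le\la\le C\langle E\rangle$ and using \eqref{eq:ids}, we get $\Re\theta'\gtrsim\langle E\rangle^{-2}$. So $w_u$ is negligible in that strip.

The same reasoning gives the same lower bound on the ray $E=(-2+i)\eta$ for large $\eta$. On this ray, $-\log|\beta|\lesssim\sum_n\eta/(\eta^2+n^2)\lesssim1$. Lemma~\ref{lem:PL}(i) now applies to $w_u$ in $\{\Im E>0\}$.
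\end{proof}

We record the form in which Lemma~\ref{lem:PL} will usually be applied.

\begin{lemma}\label{lem:unique}
Let $F$ be harmonic and negligible in $\Omega$. Suppose that $F$ tends to zero at all boundary points other than band endpoints, and that $F=O(\log(1/|E-e|))$ near each endpoint $e$. Then $F=0$.
\end{lemma}

\begin{proof}
Near $e$, the domain omits a segment issuing from $e$. The Phragm\'en--Lindel\"of theorem in a slit disc shows that $F\to0$ at $e$ as well. Now apply Lemma~\ref{lem:PL}(ii) to $|F|$, extended by zero to $\sigma(u)$.
\end{proof}

\section{The actions}\label{sec:actions}

\subsection{Analyticity}
Let $\Gamma_n$ be a semicircle in the upper half-plane from an interior point of $\sigma_{n-1}$ to an interior point of $\sigma_n$. Since $\theta\,\rmd E$ is real on the bands, Cauchy's theorem gives
\begin{equation}\label{eq:contour}
I_n=-\frac1b\Im\int_{\Gamma_n}\theta(E)\,\rmd E .
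\end{equation}

\begin{lemma}\label{lem:analytic}
The function $I_n$ is real analytic on $H^s_0$ and does not vanish identically. For $m\ge s$, the vector field $X_n:=\partial_x\nabla I_n$ is real analytic on $H^m_0$. If $m\ge0$ and $u$ ranges over a compact subset of $H^{m-1/4}$, then $\|X_n(u)\|_{H^m}\le C(1+\|u\|_{H^m})$.
\end{lemma}

\begin{proof}
At the endpoints of $\Gamma_n$, the eigenvalue is simple and has nonzero slope. So $\theta,p,q$ are analytic in $(E,u)$ up to these endpoints, and the same arc serves for all nearby potentials. Hence $I_n$ is analytic, and $\nabla I_n=-b^{-1}\Im\int_{\Gamma_n}pq\,\rmd E$.

By the eigenvalue equations and \eqref{eq:product}, $p$ and $q$ are analytic in $u\in H^m$ with values in $H^{m+1}$. On a compact subset of $H^{m-1/4}$ they are bounded in $H^{m+3/4}$. The equations then give $\|p\|_{H^{m+1}}+\|q\|_{H^{m+1}}\lesssim1+\|u\|_{H^m}$. Since $p$ and $q$ are bounded in $L^\infty$, the same bound holds for $pq$.

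For $u=0$ all gaps are closed. Thus $\la_{n-1}(\theta_*)=\la_n(\theta_*)$ at a unique $\theta_*\in\R/\Z$, with eigenvectors $e^{ijx}$ and $e^{ij'x}$. For $u=\varepsilon\cos((j-j')x)$, first-order perturbation theory gives $\la_n-\la_{n-1}\ge|\varepsilon|-O(\varepsilon^2)$ near $\theta_*$. The two eigenvalues also remain distinct elsewhere. By Proposition~\ref{prop:boundary}(i), the gap opens.
\end{proof}

\subsection{A comparison principle}
Define
\[
W_u(E):=\frac1{2\pi}\int_\R G_\HH(E,\la)\,(k_u-k_0)(\la)\,\rmd\la .
\]
We have
\begin{equation}\label{eq:Gavg}
G_\HH(E,\la)=\int_{|\Im E|}^{\Im E+2b}\frac{\eta\,\rmd\eta}{(\Re E-\la)^2+\eta^2}.
\end{equation}
By \eqref{eq:ids}, $W_u$ is continuous on $\overline\HH$, vanishes on $\partial\HH$, and is $O(\langle E\rangle^{2r})$, where $2r<1$. Its Laplacian is the measure $-(k_u-k_0)\,\rmd\la$ on the real axis. In the upper half-plane it is the Poisson integral of its values on $\R$.

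On $\R$, formula \eqref{eq:thouless} gives $W_u'=\varphi_0-\varphi_u$, and $W_u(-\infty)=0$. Since $\varphi_0=0$ on $\sigma(0)=[1/a,\infty)$, we may set
\[
V_0(\la):=-\int_\la^\infty\varphi_0,\qquad V_u:=V_0-W_u .
\]
Then $V_u'=\varphi_u\ge0$, so $V_u$ is constant on each band. Write
\[
V_u=-bT_n(u)\ \text{ on }\sigma_n,\qquad\text{so that}\qquad T_{n-1}-T_n=I_n .
\]

\begin{lemma}[Comparison]\label{lem:comparison}
If $T_n(u)\ge T_n(v)$ for all $n\ge0$, then $W_u\ge W_v$.
\end{lemma}

\begin{proof}
Suppose $k_u(\la)<k_v(\la)$, and let $n=\lfloor k_u(\la)\rfloor$. By \eqref{eq:kn}, we have $\la<\max\sigma_n(u)$ and $\la>\min\sigma_n(v)$. Hence
\[
V_u(\la)\le-bT_n(u)\le-bT_n(v)\le V_v(\la),
\]
that is, $W_v(\la)\le W_u(\la)$. So the Laplacian $(k_u-k_v)\,\rmd\la$ of $W_v-W_u$ is nonnegative on the open set where $W_v>W_u$. Therefore $(W_v-W_u)_+$ is subharmonic in $\HH$, and it vanishes by Lemma~\ref{lem:PL}(ii).
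\end{proof}

\subsection{Sobolev norms}
For $\ka\ge1$, put $\|u\|_\ka^2:=\sum_m(|m|+\ka)^{2s}|\widehat u(m)|^2$. A subset of $H^s$ is relatively compact if and only if $\|u\|_\ka\to0$ uniformly on it as $\ka\to\infty$. The next lemma uses the perturbation determinant of \cite{KVZ,HKV}.

\begin{lemma}\label{lem:trace}
There is $\varepsilon_0>0$ such that, for $u\in H^s_0$ and $\ka\ge1$ with $\|u\|_\ka^2\le\varepsilon_0$,
\[
\|u\|_\ka^2\asymp\int_\ka^\infty\eta^{2s}W_u(i\eta)\,\rmd\eta .
\]
Moreover, $W_u(i\eta)\to0$ as $\eta\to\infty$ for every $u\in H^s_0$.
\end{lemma}

\begin{proof}
For $\theta\in[0,1]$, $\Re z\le0$, and $|z|=\eta\ge\ka$, let $R=(f(D+\theta)-z)^{-1}$ and $\Xi=R^{1/2}uR^{1/2}$. Since $|f(n+\theta)-z|\gtrsim|n|+\eta$,
\[
\|\Xi\|_{\mathfrak S_2}^2\lesssim A(\eta):=\sum_m\frac{\log(2+|m|/\eta)}{|m|+\eta}|\widehat u(m)|^2\lesssim\eta^{-1-2s}\varepsilon_0 .
\]
So $\mathcal D(z):=\int_0^1\sum_{j\ge2}j^{-1}\tr\Xi^j\,\rmd\theta$ converges. It is real on the negative axis, and $\mathcal D,\mathcal D'\to0$ as $z\to-\infty$. Because $u$ has mean zero, the resolvent series gives
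\[
\mathcal D''(z)=\int_0^1\tr\bigl[(L(\theta)-z)^{-2}-R^2\bigr]\rmd\theta=2\int\frac{(k_u-k_0)(\la)}{(\la-z)^3}\,\rmd\la .
\]
Integrating twice, we obtain $\Im\mathcal D(z)=\int(k_u-k_0)\Im(\la-z)^{-1}\,\rmd\la$. By \eqref{eq:Gavg},
\[
W_u(i\eta)=\frac1{2\pi}\int_\eta^{\eta+2b}\Im\mathcal D(iy)\,\rmd y=O(A(\eta)).
\]
This proves the last assertion, since the smallness condition holds for large $\ka$.

The terms with $j\ge3$ are $O(\varepsilon_0^{1/2}A(\eta))$. The term $j=2$ contributes to $\Im\mathcal D(i\eta)$ the quantity
\[
\frac12\sum_m|\widehat u(m)|^2\int_\R\frac{\eta\,(f(\xi)+f(\xi+m))\,\rmd\xi}{(f(\xi)^2+\eta^2)(f(\xi+m)^2+\eta^2)}\gtrsim\sum_m\frac{|\widehat u(m)|^2}{|m|+\eta},
\]
where we kept only $m\ge0$ and $\eta\le\xi\le2\eta$. Since $-1<2s<0$, both the last sum and $A(\eta)$ have integrals comparable to $\|u\|_\ka^2$ against $\eta^{2s}\,\rmd\eta$ on $[\ka,\infty)$. Taking $\varepsilon_0$ small completes the proof.
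\end{proof}

\begin{prop}[Actions, spectrum, and compactness]\label{prop:actions}
\leavevmode
\begin{enumerate}[(i)]
\item For $u\in H^s_0$, one has $T_n(u)=\sum_{m>n}I_m(u)$, and the actions determine $\sigma(u)$.
\item The series $\sum n^{1+2s}I_n$ converges uniformly on compact subsets of $H^s_0$.
\item If this series is bounded and converges uniformly on a connected set $\mathcal K\subset H^s_0$, then $\mathcal K$ is relatively compact.
\end{enumerate}
\end{prop}

\begin{proof}
On $[1/a,\infty)$ we have $W_u=-V_u$, which is nonincreasing. Let $\ell\ge-\infty$ be its limit. The Poisson representation gives $W_u(i\eta)\to\ell/2$, so $\ell=0$ by Lemma~\ref{lem:trace}. Hence $T_n\to0$, which proves the formula for $T_n$, and
\begin{equation}\label{eq:Wright}
W_u(\la)=\int_\la^\infty\varphi_u,\qquad\la\ge1/a .
\end{equation}
If $u$ and $v$ have the same actions, Lemma~\ref{lem:comparison} gives $W_u=W_v$. Then $k_u=k_v$, and $\sigma(u)=\sigma(v)$. This proves (i).

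The constant potential $c$ has $V_c(\la)=V_0(\la+c)-bc$, and so $T_n(c)=c$ for all $n$. Comparing $u$ with the constants $0$ and $c=T_0(u)$, we find
\begin{equation}\label{eq:Wleft}
0\le W_u(\la)\le\int_\la^{\la+c}(b-\varphi_0)\le\frac{C(c)}{\langle\la\rangle},\qquad\la\le1/a .
\end{equation}
The last inequality follows from \eqref{eq:thouless}. Since $W_u\ge0$, the Poisson representation and Lemma~\ref{lem:trace} yield
\begin{equation}\label{eq:normW}
\|u\|_\ka^2\asymp\int_\R(|\la|+\ka)^{2s}W_u(\la)\,\rmd\la\qquad\text{if }\|u\|_\ka^2\le\varepsilon_0 .
\end{equation}
On a compact set, $\gamma_n\subset(n/2,\infty)$ for all large $n$. So \eqref{eq:Wright} and \eqref{eq:normW} give $\sum_{n\ge\ka}n^{1+2s}I_n\lesssim\|u\|_\ka^2$ for large $\ka$. This proves (ii).

In (iii), $T_0$ is bounded on $\mathcal K$. Since $V_0(\min\sigma)\ge V_u(\min\sigma)=-bT_0$ and $V_0(-\infty)=-\infty$, the spectra are uniformly bounded below. Since $u$ has mean zero, the Ky Fan principle gives
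\[
\sum_{j=0}^{2n}\la_j(\theta)\le\sum_{j=0}^{2n}f(j+\theta)\lesssim n^2,\qquad\theta\in[0,1],\quad n\ge1.
\]
Hence $\la_n(\theta)\le Cn$ on $\mathcal K$. By \eqref{eq:Wright}--\eqref{eq:normW}, for $u\in\mathcal K$ the condition $\|u\|_\ka^2\le\varepsilon_0$ implies
\[
\|u\|_\ka^2\le\epsilon(\ka):=C\ka^{2s}\log(2+\ka)+C\sup_{\mathcal K}\sum_nn(n+\ka)^{2s}I_n ,
\]
and $\epsilon(\ka)\to0$. For large $\ka$, we have $\epsilon(\ka)<\varepsilon_0$, and the condition holds at a fixed point of $\mathcal K$. By connectedness it then holds on all of $\mathcal K$. So $\|u\|_\ka\to0$ uniformly on $\mathcal K$.
\end{proof}

\section{The angles and the inverse spectral problem}\label{sec:angles}

\subsection{The normalized Bloch function}
The line spanned by $e^{i\theta x}p$ depends only on $E$, and not on the representative of $\theta$. A \emph{Bloch section} is a multivalued, holomorphic, nowhere vanishing choice $\psi=e^{i\theta x}p$ in these lines for which $\|\psi\|:=\|p\|$ is single-valued. It is determined by $\|\psi\|$ up to a unimodular constant. Continuation along a loop multiplies it by a unimodular constant.

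\begin{prop}\label{prop:section}
There is a Bloch section $\psi_u$ that extends holomorphically to $\widehat\Omega$, has norm one on the boundary, and satisfies
\begin{equation}\label{eq:section}
e^{-w_u}\le C_0^{-1}|\beta|\,\|K\|\le\|\psi_u\|\le1 .
\end{equation}
It is unique up to a unimodular constant.
\end{prop}

\begin{proof}
Write locally $K=p_*(q_*,\cdot)$ with holomorphic $p_*,q_*$. Both $\log\|p_*\|$ and $\log\|q_*\|$ are subharmonic. The Riesz measure $\varpi$ of the first does not depend on any choice. By Lemma~\ref{lem:K}, the function $\log(C_0/(|\beta|\|K\|))$ is nonnegative and superharmonic, and its Riesz measure is at least $\varpi$. It therefore dominates the Green potential $N$ of $\varpi$ in $\Omega$.

The function $-N-\log\|p_*\|$ is harmonic, so locally it equals $\log|g|$ with $g$ holomorphic. The functions $ge^{i\theta x}p_*$ form a Bloch section of norm $e^{-N}$, which satisfies \eqref{eq:section}.

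Near a boundary point, use the coordinate $\theta$, and take for $p_*$ the eigenvector from Lemma~\ref{lem:family}(i). Then $\varpi$ has bounded density in a half-disc, so $N$ tends to zero on its diameter. Thus $|g|\to1$ there, and $g$ extends by reflection. Uniqueness follows from Lemma~\ref{lem:unique}, applied to the logarithm of the quotient of two norms.
\end{proof}

\begin{definition}
If $\gamma_n\ne\emptyset$, then $e^{-i\alpha_n(u)}$ is the multiplier of $\psi_u$ along $\mathcal C_n$.
\end{definition}

The normalized section of $u(\cdot+y)$ is $e^{-i\theta y}\psi_u(\cdot+y)$. By Proposition~\ref{prop:boundary}(ii),
\begin{equation}\label{eq:translation}
\zeta_n(u(\cdot+y))=e^{iny}\zeta_n(u).
\end{equation}

\begin{lemma}\label{lem:continuity}
Each $\zeta_n$ is continuous on $H^s_0$.
\end{lemma}

\begin{proof}
Let $u_j\to u$. Since $I_n$ is continuous, we may assume that $\gamma_n(u)\ne\emptyset$. Every compact subset of $\Omega_u$ lies in $\Omega_{u_j}$ for large $j$. On it, the quasimomenta and suitable local eigenvectors converge. By Lemma~\ref{lem:family}(iii), so do the moduli of the Blaschke products.

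Locally, $\log\|\psi_{u_j}\|$ is the sum of a convergent function and a harmonic function. By \eqref{eq:section}, the harmonic functions are bounded above, and they are bounded at any point where $\theta'\ne0$. Along a subsequence, $\log\|\psi_{u_j}\|-\log\|\psi_u\|$ therefore converges locally uniformly to a harmonic function $F$ with $|F|\le w_u$.

Consider a boundary point of $\widehat\Omega_u$ that is not a band endpoint. The eigenvalue there is simple with nonzero slope. So we can choose convergent local eigenvectors in a fixed half-disc, of norm one on its diameter. The harmonic functions above then vanish on the diameter, and they are uniformly bounded by \eqref{eq:section}. By reflection, $F$ vanishes on the diameter. Near a band endpoint $e$, $|\theta'|$ is bounded below, so $w_u=O(\log(1/|E-e|))$. Lemma~\ref{lem:unique} gives $F=0$.

Hence $\psi_{u_j}\to\psi_u$ on small discs, up to unimodular constants. Covering $\mathcal C_n$ by a finite chain of discs shows that the multipliers converge.
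\end{proof}

\subsection{Proof of Theorem~\ref{thm:inverse}: the inverse spectral problem}

\begin{proof}
We may assume $s<0$. Part (i) follows from Proposition~\ref{prop:actions}(i) and the observation after Proposition~\ref{prop:boundary}.

For (ii), note that $\varphi_u=\varphi_v$. So the quasimomenta are $\theta$ and $\theta+c$ for a constant $c\in[0,1)$. Write $\psi_u=e^{i\theta x}p$ and $\psi_v=e^{i(\theta+c)x}\widetilde p$. The loops $\mathcal C_n$ generate the homology of $\Omega$, so the two sections have the same multiplier along every loop. The linear map $J(E):p\mapsto\widetilde p$ between the eigenlines thus depends only on $E$ and the representative of $\theta$. It follows that
\[
\mathcal J(E):=e^{i\theta x}J(E)K_u(E)e^{-i\theta x}
\]
is a single-valued holomorphic family of operators on $L^2(0,2\pi)$. By \eqref{eq:section},
\[
\|\mathcal J\|\lesssim\|K_u\|\,\|\psi_v\|/\|\psi_u\|\le C_0/|\beta| .
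\]

For $\theta\in\partial\cS$, the vectors $p$ attached to the boundary points over $\theta$ form an orthonormal eigenbasis of $L_u(\theta)$. The vectors $\widetilde p$ form one of $L_v(\theta+c)$. Let $U(\theta)$ be the unitary operator with $U(\theta)p=\widetilde p$. It is covariant, and
\begin{equation}\label{eq:intertwine}
U(\theta)L_u(\theta)U(\theta)^*=L_v(\theta+c).
\end{equation}

We extend $U$ to the strip. Let $\beta_j$ be the convergent product $\beta$ with its first $j$ factors removed, and put
\[
\chi_j(E):=\beta_j(E)\Bigl(\frac{ij}{E+ib+ij}\Bigr)^2 .
\]
Then $|\chi_j|\le1$ and $\chi_j\to1$ pointwise on $\overline\HH$. Moreover, $\|\chi_j\mathcal J\|=O(|E|^{-2})$ at infinity. For $m\in\Z$, apply Cauchy's theorem in $\Omega$ to $e^{2\pi im\theta}\chi_j\mathcal J\,\rmd E$. By Proposition~\ref{prop:boundary}(ii), it says that the integral
\[
\int e^{2\pi im\theta}\,e^{i\theta x}U(\theta)\chi_j(L_u(\theta))e^{-i\theta x}\,\rmd\theta
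\]
has the same value over $[0,1]$ as over $[0,1]-ib$. Letting $j\to\infty$, we may remove the factor $\chi_j(L_u(\theta))$.

So the two boundary functions $e^{i\theta x}U(\theta)e^{-i\theta x}$ on the annulus $\cS/\Z$ have the same Laurent coefficients. Their Poisson extension is therefore holomorphic. Consequently $U$ extends to a bounded, covariant, holomorphic family in $\cS$. Its boundary values are unitary, so $\|U(\theta)\|\le1$.

Exchanging $u$ and $v$, we extend $U^{-1}$ in the same way. Bounded holomorphic families have strong boundary values almost everywhere, so the two extensions are inverse to each other. Both are contractions, and hence $U(\theta)$ is unitary throughout $\cS$. For any $g\in L^2$,
\[
4\|U'(\theta)g\|^2=\Delta_\theta\|U(\theta)g\|^2=0 .
\]
Thus $U$ is constant.

By covariance, $U$ commutes with $e^{ix}$, so it is a multiplication operator. Relation \eqref{eq:intertwine} holds with this constant $U$ for almost every real $\theta$. It shows that $U\cQ=\cQ$ and that, as forms on $\cQ$,
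\[
U^*\bigl(D+c+\mu e^{-ac}B-v\bigr)U=D+\mu B-u
\]
for almost every $\mu>0$. Hence $e^{-ac}U^*BU=B$, because $\cQ$ is a form core for $B$. The eigenvalues of $B$ are the simple eigenvalues $e^{-an}$, $n\in\Z$. So $c=0$ and $U$ is a Fourier multiplier. Being also a multiplication operator, $U$ is a scalar, and $u=v$.
\end{proof}

\section{The flows generated by the actions}\label{sec:flows}

Let $\mathscr A$ be the algebra of smooth periodic $g$ for which $Bg$ is smooth. On $\mathscr A$ we have $Bg=g(\cdot+ia)$, so $B$ is multiplicative. If $u$ is smooth, the eigenvectors of $L(\theta)$ lie in $\mathscr A$, and its resolvent maps $C^\infty$ into $\mathscr A$.

Fix $E_*$ with $\Im E_*>0$. Let $\theta_*,\mu_*,p_*,q_*$ be the corresponding objects from Proposition~\ref{prop:count}, and let $\rho=p_*q_*=\nabla_u\theta(E_*)$. Regarding $p_*$ and $q_*$ as multiplication operators, define
\[
Y(\theta):=p_*\bigl(1-e^{-a(D+\theta-\theta_*)}\bigr)^{-1}q_*,\qquad Y^\dagger(\theta):=Y(\bar\theta)^* .
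\]
These are covariant meromorphic families of bounded operators, and they depend on $\theta$ only through $\mu$. In $\overline\cS$, the poles of $Y$ lie in $\theta_*+\Z$, and $Y^\dagger$ has no poles. On $\partial\cS$ we have $Y^\dagger=Y^*$.

\begin{lemma}[A Lax identity]\label{lem:lax}
One has $[L(\theta),Y(\theta)]=D\rho$ and $[L(\theta),Y^\dagger(\theta)]=D\bar\rho$, where the right sides are multiplication operators. For rough $u$, the identities hold after multiplication on both sides by a resolvent of $L(\theta)$.
\end{lemma}

\begin{proof}
By continuity we may assume that $u$ is smooth. Then $p_*$ and $B^{-1}q_*$ lie in $\mathscr A$. Put $M=D+\mu B-u-E_*+\theta_*$, which differs from $L(\theta)$ by a scalar. For $g\in\mathscr A$, the equations for $p_*$ and $q_*$ give
\begin{align*}
M(p_*g)&=p_*Dg+(Bp_*)(\mu B-\mu_*)g,\\
q_*Mg&=D(q_*g)+(\mu B-\mu_*)\bigl(g\,B^{-1}q_*\bigr).
\end{align*}
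The middle factor of $Y$ equals $-\mu_*(\mu B-\mu_*)^{-1}$. It commutes with $D$ and maps $C^\infty$ into $\mathscr A$. Therefore
\[
[M,Y]=-\mu_*\bigl(q_*Bp_*-p_*B^{-1}q_*\bigr)=D(p_*q_*),
\]
where the last step uses the two equations again. The second identity is the adjoint of the first.
\end{proof}

For an open gap $\gamma_n$, let $\mathfrak m_n$ be the harmonic measure of $\sigma_0\cup\dots\cup\sigma_{n-1}$ in $\Omega$. For $c\in\C$, let $\partial_c$ be the real derivative along the vector $c$.

\begin{lemma}[Motion of the angles]\label{lem:motion}
Let $H=\sum_j\Im(c_j\theta(E_j))$ be a finite sum with $\Im E_j>0$. Along any solution of $\partial_tu=\partial_x\nabla H(u)$ in $H^s$, the spectrum is constant, and
\[
\alpha_n(u(t))=\alpha_n(u(0))+tb\sum_j\partial_{c_j}\mathfrak m_n(E_j)
\]
for every open gap.
\end{lemma}

\begin{proof}
We treat $H=\Im(c\,\theta(E_*))$. For a sum, one adds the operators $Z$ below. Let $Z=\frac12(cY-\bar cY^\dagger)$. By Lemma~\ref{lem:lax}, $\partial_tu=[L,Z]$. For $\theta\in\overline\cS$ we have $\Im\langle g,L(\theta)g\rangle\ge-b\|g\|^2$, so $R=(L(\theta)+2ib)^{-1}$ exists, and $\partial_tR=[Z,R]$.

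Away from the poles of $Z$, the solution of $\partial_t\mathcal U=Z\mathcal U$ with $\mathcal U(0)=1$ therefore conjugates $L_{u(0)}(\theta)$ to $L_{u(t)}(\theta)$. It is unitary on $\partial\cS$. Taking $\theta$ real shows that the band functions are conserved. So are $\Omega$ and the function $\theta(E)$, and in particular $\theta_*$.

Write $\psi_{u(0)}=e^{i\theta x}p(0)$, and set $p(t)=\mathcal U(t)p(0)$ and $\psi(t)=e^{i\theta x}p(t)$. Outside the discrete set where $\theta(E)\in\theta_*+\Z$, this is a Bloch section for $u(t)$. It has norm one on the boundary and the same multipliers as $\psi_{u(0)}$.

We estimate its norm. Choose the representative with $|\Re(\theta-\theta_*)|\le\frac12$. Then
\[
Y(\theta)=\frac{p_*(q_*,\cdot)}{a(\theta-\theta_*)}+O(1),\qquad Y^\dagger(\theta)=O(1).
\]
An eigenvector $p$ of $L(\theta)$ with eigenvalue $E$ satisfies
\[
\frac{(q_*,p)}{\theta-\theta_*}=\frac1{E-E_*}\Bigl(q_*,\frac{L(\theta)-L(\theta_*)}{\theta-\theta_*}\,p\Bigr).
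\]
By Lemma~\ref{lem:family}(ii), the last pairing is $O(\langle E\rangle^{1/2}\|p\|)$. Near $E_*$ we may scale $p$ so that $p=p_*+O(|E-E_*|)$, and the pairing is then $1+O(|E-E_*|)$. Hence
\[
\Bigl\|Zp-\frac{c}{2a(E-E_*)}\,p\Bigr\|\le C\|p\|,
\]
uniformly in $E$ and locally uniformly in $t$. Integrating in time gives
\[
\log\|\psi(t)\|=\log\|\psi_{u(0)}\|+\frac t{2a}\Re\frac c{E-E_*}+O(1).
\]

Let $G(E,E_*)\sim-\log|E-E_*|$ be the Green function of $\Omega$, and let $\partial_c$ act on its pole. The function $\partial_cG$ vanishes on the boundary and differs from $\Re(c/(E-E_*))$ by a bounded function. Consider
\[
F=\log\|\psi(t)\|-\log\|\psi_{u(t)}\|-\frac t{2a}\partial_cG .
\]
It is harmonic off a discrete set and locally bounded, so it is harmonic in $\Omega$. It vanishes on the boundary, and it is negligible by \eqref{eq:section}. By Lemma~\ref{lem:unique}, $F=0$.

Choose $\mathcal C_n$ to avoid the discrete set and to leave $E_*$ outside. The outward flux of $G$ through it is $2\pi\mathfrak m_n(E_*)$. So the quotient $\psi(t)/\psi_{u(t)}$ has multiplier $\exp(itb\,\partial_c\mathfrak m_n(E_*))$ along $\mathcal C_n$. This multiplier also equals $e^{i\alpha_n(u(t))-i\alpha_n(u(0))}$.
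\end{proof}

\begin{prop}[The torus action]\label{prop:torus}
Let $(c_m)$ be a finitely supported real sequence. The vector field $\sum c_mX_m$ has a global flow $\Psi^t$ on $H^s_0$, and
\[
\zeta_n(\Psi^tu)=e^{ic_nt}\zeta_n(u),\qquad n\ge1 .
\]
This flow preserves $H^0_0$, the $L^2$ norm, and smoothness.
\end{prop}

\begin{proof}
Near a given potential, replace the integrals \eqref{eq:contour} by Riemann sums with nodes in the open upper half-plane. The resulting vector fields converge uniformly on a neighbourhood to $\sum c_mX_m$, which is Lipschitz there. So the local flows converge. Lemmas~\ref{lem:motion} and~\ref{lem:continuity} show that the actions are conserved in the limit, and that $\alpha_n$ moves with speed
\[
-\sum_mc_m\int_{\Gamma_m}\rmd\mathfrak m_n=\sum_mc_m\bigl(\mathfrak m_n|_{\sigma_{m-1}}-\mathfrak m_n|_{\sigma_m}\bigr)=c_n .
\]
A trajectory is connected and has constant actions. It is therefore relatively compact by Proposition~\ref{prop:actions}, and the flow is global.

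Using the linear bound of Lemma~\ref{lem:analytic} successively for $m=0,\frac14,\frac12,\dots$ shows that $H^m$ regularity persists. The $L^2$ norm is conserved because translation invariance of $I_m$ gives $(u,X_m(u))=0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:coordinates}: global action--angle coordinates}\label{sec:coordinates}

Let $P(u)=\frac12\|u\|^2$. The next argument is in the spirit of Lax's variational construction of finite-gap solutions of KdV \cite{Lax}.

\begin{prop}\label{prop:variational}
Let $N\ge1$. Every $u\in H^0_0$ satisfies $P(u)\ge\sum_{n\le N}nI_n(u)$. For every $y\in(0,\infty)^N$ there is $u\in H^0_0$ with
\[
I_n(u)=y_n\ \ (n\le N),\qquad I_n(u)=0\ \ (n>N),\qquad P(u)=\sum_{n\le N}ny_n .
\]
\end{prop}

\begin{proof}
The map $\mathbf I=(I_1,\dots,I_N)$ is analytic on $H^0_0$. It is weakly sequentially continuous there, because it is continuous on $H^{-1/4}_0$. By Lemma~\ref{lem:analytic}, the open set $\mathcal O$ on which all its components are positive is dense.

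On $\mathcal O$, the map $\mathbf I$ is a submersion. Indeed, suppose that $\sum c_n\nabla I_n(u)$ is a constant function. Then $u$ is a fixed point of the flow in Proposition~\ref{prop:torus}, and this forces $c_1=\dots=c_N=0$.

For $y\in(0,\infty)^N$, define
\[
\Lambda(y):=\inf\{P(u):\mathbf I(u)=y\}-\sum_{n\le N}ny_n\in(-\infty,+\infty].
\]
By weak compactness, $\Lambda$ is lower semicontinuous, and the infimum is attained whenever it is finite.

A minimizer satisfies $u=\sum_{n\le N}c_n\nabla I_n(u)+\mathrm{const}$, and so $\partial_xu=\sum c_nX_n(u)$. By translation invariance, $t\mapsto u(\cdot+t)$ is an integral curve of $\sum c_nX_n$. Comparing Proposition~\ref{prop:torus} with \eqref{eq:translation}, we find
\[
c_n=n\quad(n\le N),\qquad\zeta_n(u)=0\quad(n>N).
\]
In particular, $P-\sum_{n\le N}nI_n$ has a critical point at $u$. A local right inverse of $\mathbf I$ now gives
\[
\Lambda(y')\le\Lambda(y)+o(|y'-y|)\qquad\text{as }y'\to y .
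\]

So the set $\{\Lambda<\infty\}$ is open. On it, $\Lambda$ is continuous and has nonpositive upper Dini derivatives in all directions, so it is locally constant. By lower semicontinuity, each finite level set is then both open and closed. Since $\mathcal O\ne\emptyset$, the function $\Lambda$ is a finite constant on $(0,\infty)^N$. Letting $u\to0$ in $\mathcal O$ shows that this constant is zero. This proves both assertions, the first one by density of $\mathcal O$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coordinates}]
Part (i) is contained in Lemma~\ref{lem:analytic} and Proposition~\ref{prop:torus}. The map $\Phi$ is injective by Theorem~\ref{thm:inverse}.

Let $s=0$. Proposition~\ref{prop:variational} gives $\|\Phi(u)\|_{h^{1/2}}^2\le P(u)$. Given $z\in h^{1/2}$, choose $z^N\to z$ in $h^{1/2}$ such that $z^N_n\ne0$ exactly for $n\le N$. Propositions~\ref{prop:variational} and~\ref{prop:torus} provide $u_N$ with $\Phi(u_N)=z^N$ and $P(u_N)=\|z^N\|_{h^{1/2}}^2$. By Lemma~\ref{lem:continuity}, a weak limit point $u$ satisfies $\Phi(u)=z$ and $P(u)\le\|z\|_{h^{1/2}}^2$. So $\Phi$ is onto, and by injectivity \eqref{eq:parseval} holds for all $u$.

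Both $\Phi$ and $\Phi^{-1}$ are weakly sequentially continuous, by Lemma~\ref{lem:continuity}, injectivity, and \eqref{eq:parseval}. Identity \eqref{eq:parseval} upgrades weak convergence to norm convergence in both directions.

Now let $-\frac12<s<0$. Lemma~\ref{lem:continuity} and Proposition~\ref{prop:actions}(ii) show that $\Phi:H^s_0\to h^{s+1/2}$ is continuous. For a compact set $\mathcal Z\subset h^{s+1/2}$, let
\[
\mathcal Z':=\{(\tau z_1,\dots,\tau z_N,0,\dots):z\in\mathcal Z,\ N\ge1,\ 0\le\tau\le1\}.
\]
This set is connected in $h^{1/2}$, so $\mathcal K=\Phi^{-1}(\mathcal Z')$ is connected in $H^0_0$. By Proposition~\ref{prop:actions}(iii), its closure in $H^s_0$ is compact. The image of this closure is closed and contains $\mathcal Z'$, so it contains $\mathcal Z$. Thus $\Phi$ is a proper continuous bijection, and hence a homeomorphism.

Part (iii) now follows from Theorem~\ref{thm:inverse}(i).
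\end{proof}

\section{Proof of Theorem~\ref{thm:dynamics}: the long-time dynamics}\label{sec:dynamics}

Equation \eqref{eq:ILW} reads $\partial_tu=X_{\mathcal H}(u):=\partial_x\nabla\mathcal H(u)$, where $\mathcal H(u)=\frac12(u,\mathcal M_\delta u)-\frac13(u,u^2)$. The next lemma is the Lax pair of \cite{KAS,HKV} in our notation.

\begin{lemma}\label{lem:commute}
On $H^s_0$, $-\frac12<s\le0$, the flow $S_t$ preserves each $I_n$ and commutes with the flow of each $X_n$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:GL} and density, it suffices to treat smooth $u$. Put $\phi=-(D+\mathcal M_\delta+\delta^{-1})u$. Then $B\phi-\phi=2Du$, so $\phi\in\mathscr A$. Let $E,\theta,p,q$ be as in Proposition~\ref{prop:count}, and put $\nu=E-\theta$. Using $(D-\nu+\mu B)p=up$, we compute
\begin{align*}
(L(\theta)-E)\bigl((D-\nu)^2+\phi\bigr)p
&=(D^2u+D\phi)p+2(Du)(D-\nu+\mu B)p\\
&=p\,D\bigl(u^2-\mathcal M_\delta u-\delta^{-1}u\bigr).
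\end{align*}
The pairing of the left side with $q$ vanishes. Translation invariance of $\theta$ gives $(pq,Du)=0$. Hence $(\nabla_u\theta,X_{\mathcal H})=0$. By \eqref{eq:contour}, $(\nabla I_n,X_{\mathcal H})=0$, and $I_n$ is conserved.

Differentiate the last identity in $u$ and use the symmetry of the Hessians. This gives $\rmd X_n[X_{\mathcal H}]=\rmd X_{\mathcal H}[X_n]$. Let $\Psi^\tau$ be the flow of $X_n$, and put $v=\Psi^\tau S_tu$ and $g=\partial_tv-X_{\mathcal H}(v)$. Then $\partial_\tau g=\rmd X_n(v)[g]$, and $g=0$ at $\tau=0$. Since $\rmd X_n(v)$ is bounded on each $H^m_0$, we get $g=0$. So $v$ solves \eqref{eq:ILW}, and uniqueness of smooth solutions gives $\Psi^\tau S_t=S_t\Psi^\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dynamics}]
Let $\mathcal G$ be the set of indices of the open gaps of $u_0$. By Theorem~\ref{thm:coordinates}, the angles identify $\Iso(u_0)$ with the compact group $\T^{\mathcal G}$. By Lemma~\ref{lem:commute}, $S_t$ is a continuous flow on this group and commutes with a dense subgroup of translations. Each $S_t$ is therefore a translation. The translations form a continuous one-parameter subgroup, which has the form $(\omega_nt)_{n\in\mathcal G}$. This is \eqref{eq:linear}, with $\omega_n=0$ for closed gaps.

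A continuous function on a compact group is Bohr almost periodic along any one-parameter subgroup. This proves the first assertion of (i).

For the second, let $\mathcal K$ be the closure of the orbit in $L^2$. By \eqref{eq:linear}, every orbit in $\mathcal K$ is dense in $\mathcal K$. Extend $\mathcal H$ by $+\infty$ outside $H^{1/2}$. By the Gagliardo--Nirenberg inequality, upper bounds on $P$ and $\mathcal H$ control the $H^{1/2}$ norm, and so $\mathcal H$ is lower semicontinuous on $L^2$. Since $\mathcal H$ is conserved by smooth solutions, we get $\mathcal H(v')\le\mathcal H(v)$ whenever $v'$ lies in the orbit closure of $v$. Hence $\mathcal H$ is constant on $\mathcal K$. It follows that $L^2$ convergence in $\mathcal K$ implies $H^{1/2}$ convergence, and (i) is proved.

For (ii), the distance from $\Phi(S_tv_0)$ to the torus $\Phi(\Iso(u_0))$ is at most $\|\Phi(v_0)-\Phi(u_0)\|_{h^{s+1/2}}$ for every $t$. This torus is compact and $\Phi^{-1}$ is continuous, which gives the claim.

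For (iii), density and quasi-periodicity follow from Theorem~\ref{thm:coordinates} and \eqref{eq:linear}. If $\mathcal G$ is finite, then $u_0\in L^2$. By \eqref{eq:translation} and Proposition~\ref{prop:torus}, we have $\partial_xu_0=\sum_{n\in\mathcal G}nX_n(u_0)$. Lemma~\ref{lem:analytic} and induction show that $u_0$ is smooth. If $\mathcal G=\{n\}$, then $\Iso(u_0)$ is the circle of translates of $u_0$, and $S_tu_0=u_0(\cdot+\omega_nt/n)$. Orbital stability is then (ii).
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABFS} {\small \textsc{Abdelouhab, L., Bona, J. L., Felland, M., Saut, J.-C.} Nonlocal models for nonlinear, dispersive waves, {\it Physica D,} {\bf 40} (1989), 360--392.}

\bibitem{AFSS} {\small \textsc{Ablowitz, M. J., Fokas, A. S., Satsuma, J., Segur, H.} On the periodic intermediate long wave equation, {\it Journal of Physics A,} {\bf 15} (1982), 781--786.}

\bibitem{AG} {\small \textsc{Armitage, D. H., Gardiner, S. J.} Classical Potential Theory, Springer, London, (2001).}

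\bibitem{BKV} {\small \textsc{Badreddine, R., Killip, R., Vi\c{s}an, M.} Asymptotic stability of Benjamin--Ono multisolitons in $L^2(\R)$, {\it arXiv preprint arXiv:2606.12951,} (2026).}

\bibitem{CFLOP} {\small \textsc{Chapouto, A., Forlano, J., Li, G., Oh, T., Pilod, D.} Intermediate long wave equation in negative Sobolev spaces, {\it Proceedings of the American Mathematical Society, Series B,} {\bf 11} (2024), 452--468.}

\bibitem{FM} {\small \textsc{Flaschka, H., McLaughlin, D. W.} Canonically conjugate variables for the Korteweg--de Vries equation and the Toda lattice with periodic boundary conditions, {\it Progress of Theoretical Physics,} {\bf 55} (1976), 438--456.}

\bibitem{GGM} {\small \textsc{Gassot, L., G\'erard, P., Miller, P. D.} A proof of the soliton resolution conjecture for the Benjamin--Ono equation, {\it arXiv preprint arXiv:2601.10488,} (2026).}

\bibitem{GL} {\small \textsc{Gassot, L., Laurens, T.} Global well-posedness for the ILW equation in $H^s(\T)$ for $s>-\frac12$, {\it arXiv preprint arXiv:2506.05149,} (2025).}

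\bibitem{Gerard} {\small \textsc{G\'erard, P.} An explicit formula for the Benjamin--Ono equation, {\it Tunisian Journal of Mathematics,} {\bf 5} (2023), 593--603.}

\bibitem{GK} {\small \textsc{G\'erard, P., Kappeler, T.} On the integrability of the Benjamin--Ono equation on the torus, {\it Communications on Pure and Applied Mathematics,} {\bf 74} (2021), 1685--1747.}

\bibitem{GKT} {\small \textsc{G\'erard, P., Kappeler, T., Topalov, P.} Sharp well-posedness results of the Benjamin--Ono equation in $H^s(\T,\R)$ and qualitative properties of its solutions, {\it Acta Mathematica,} {\bf 231} (2023), 31--88.}

\bibitem{GS} {\small \textsc{Gohberg, I. C., Sigal, E. I.} An operator generalization of the logarithmic residue theorem and the theorem of Rouch\'e, {\it Mathematics of the USSR-Sbornik,} {\bf 13} (1971), 603--625.}

\bibitem{HKV} {\small \textsc{Harrop-Griffiths, B., Killip, R., Vi\c{s}an, M.} A priori bounds and equicontinuity of orbits for the intermediate long wave equation, {\it arXiv preprint,} (2025).}

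\bibitem{Joseph} {\small \textsc{Joseph, R. I.} Solitary waves in a finite depth fluid, {\it Journal of Physics A,} {\bf 10} (1977), L225--L227.}

\bibitem{KP} {\small \textsc{Kappeler, T., P\"oschel, J.} KdV \& KAM, Springer, Berlin, (2003).}

\bibitem{KT} {\small \textsc{Kappeler, T., Topalov, P.} Global wellposedness of KdV in $H^{-1}(\T,\R)$, {\it Duke Mathematical Journal,} {\bf 135} (2006), 327--360.}

\bibitem{Kato} {\small \textsc{Kato, T.} Perturbation Theory for Linear Operators, Springer, Berlin, (1995).}

\bibitem{KVW} {\small \textsc{Killip, R., Vi\c{s}an, M., Wu, Y.} A Jost--Pais theorem for the intermediate long wave equation, {\it arXiv preprint arXiv:2610.24966,} (2026).}

\bibitem{KVZ} {\small \textsc{Killip, R., Vi\c{s}an, M., Zhang, X.} Low regularity conservation laws for integrable PDE, {\it Geometric and Functional Analysis,} {\bf 28} (2018), 1062--1090.}

\bibitem{KAS} {\small \textsc{Kodama, Y., Ablowitz, M. J., Satsuma, J.} Direct and inverse scattering problems of the nonlinear intermediate long wave equation, {\it Journal of Mathematical Physics,} {\bf 23} (1982), 564--576.}

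\bibitem{Kri} {\small \textsc{Krichever, I. M.} The averaging procedure for the soliton-like solutions of integrable systems, in {\it Mechanics, Analysis and Geometry: 200 Years after Lagrange,} North-Holland, Amsterdam, (1991).}

\bibitem{KKD} {\small \textsc{Kubota, T., Ko, D. R. S., Dobbs, L. D.} Weakly-nonlinear, long internal gravity waves in stratified fluids of finite depth, {\it Journal of Hydronautics,} {\bf 12} (1978), 157--165.}

\bibitem{Lax} {\small \textsc{Lax, P. D.} Periodic solutions of the KdV equation, {\it Communications on Pure and Applied Mathematics,} {\bf 28} (1975), 141--188.}

\bibitem{MO} {\small \textsc{Marchenko, V. A., Ostrovskii, I. V.} A characterization of the spectrum of Hill's operator, {\it Mathematics of the USSR-Sbornik,} {\bf 26} (1975), 493--554.}

\bibitem{MT} {\small \textsc{McKean, H. P., Trubowitz, E.} Hill's operator and hyperelliptic function theory in the presence of infinitely many branch points, {\it Communications on Pure and Applied Mathematics,} {\bf 29} (1976), 143--226.}

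\bibitem{PT} {\small \textsc{Pan, H.-Y., Tian, S.-F.} Soliton resolution conjecture for the Benjamin--Ono equation in the sharp well-posedness space, {\it arXiv preprint arXiv:2605.25327,} (2026).}

\bibitem{PW} {\small \textsc{Perry, P., Wu, Y.} The direct scattering transform for the intermediate long wave equation, {\it arXiv preprint arXiv:2609.32598,} (2026).}

\bibitem{SY} {\small \textsc{Sodin, M., Yuditskii, P.} Almost periodic Sturm--Liouville operators with Cantor homogeneous spectrum, {\it Commentarii Mathematici Helvetici,} {\bf 70} (1995), 639--658.}

\bibitem{ZK} {\small \textsc{Zabusky, N. J., Kruskal, M. D.} Interaction of solitons in a collisionless plasma and the recurrence of initial states, {\it Physical Review Letters,} {\bf 15} (1965), 240--243.}
\end{thebibliography}
\end{document}
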